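\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\title{Robust linear classification in subexponential time,\\ without assumptions on the inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
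Minimizing the empirical $0$--$1$ risk over the half-spaces of $\R^p$ gives a classifier that resists label noise, heavy tails and outliers, whatever the distribution of the data. The known ways of matching this guarantee take time exponential in $p$. We show that exponential time is not needed. With time and sample size $\exp(O(p^{0.999}+\eps^{-O(1)}))$, our algorithm returns a classifier whose risk exceeds that of the best half-space by at most $\eps$ plus twice the proportion of outliers. The inputs are arbitrary real vectors: there is no moment, margin or bit-length condition, and the outliers may depend on the clean data. The result extends to arbitrary Boolean functions of $p^{c}$ half-spaces, for an absolute constant $c>0$.

The proof shows that, on any finite subset of $\R^p$, half-spaces can be approximated in $L^1$ by a linear space of subexponential dimension, computed from the inputs alone.
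\end{abstract}

\section{Introduction}

A classifier trained on data that nobody has inspected must cope with wrong labels, heavy-tailed inputs and points planted by an adversary. For linear classification in $\R^p$, one procedure handles all three. Lecu\'e, Lerasle and Mathieu \cite[Theorem~1 and Remark~2]{LLM} note that the empirical risk minimizer (ERM) for the $0$--$1$ loss has excess risk of order $\sqrt{p/N}+|\cO|/N$, where $N$ is the sample size and $|\cO|$ the number of outliers. Since ERM is NP-hard to compute \cite{GR}, they turn to convex surrogate losses, which they protect from outliers by median-of-means. The resulting bounds concern the surrogate risk and need second moments, and the accompanying descent method has no bound on its number of iterations.

This article returns to the question behind that work: \emph{how much computation is needed to classify as well as the best half-space, from corrupted data with an arbitrary distribution?} Exhaustive search reaches excess risk $\eps$ in time $\exp(O(p\log(p/\eps)))$. To our knowledge, no published algorithm runs in time $\exp(o(p))$, even for a fixed $\eps$ and in the absence of outliers. In that case the problem is known as distribution-free agnostic learning of half-spaces.

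Faster algorithms have so far restricted the problem or weakened the guarantee. Polynomial $L^1$ regression \cite{KKMS} and localization \cite{ABL} need a regular input distribution, for instance a log-concave one. Kernel methods need a margin $\gamma$ and take time exponential in $1/\gamma$ \cite{SSS}. For arbitrary inputs, the known polynomial-time methods multiply the optimal risk by a factor nearly linear in $p$ \cite{KL}. Three recent works are closest to ours. Diakonikolas, Kane and Ren \cite{DKR} agnostically learn disjunctions on the Boolean cube in time $\exp(\tilde O(p^{1/3}))$. Alman, Patel and Servedio \cite{APS} learn functions of $k$ half-spaces of $\R^p$ in time $\exp(\sqrt p\,(\log p)^{O(k)})$, and Patel and Vempala \cite{PV} learn polyhedra with a margin in subexponential time. These last two results assume noiseless labels. On the negative side, polynomial time is impossible under standard average-case or cryptographic assumptions \cite{Dan,Tie}, but these lower bounds are far from exponential.

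Our main result, Theorem~\ref{thm:main}, is an algorithm with excess risk $\eps+2|\cO|/N$ and complexity $\exp(O(p^{0.999}+\eps^{-O(1)}))$, for every distribution on $\R^p\times\{-1,1\}$. As in \cite{KKMS}, it performs an $L^1$ regression on a dictionary of functions. A dictionary fixed in advance would have to be exponentially large \cite{KS}, so ours is built from the inputs. It comes from a tree that alternates between splitting the data and guessing information on the unknown half-space, a pattern used for disjunctions in \cite{DKR}.

Here is the idea. Following \cite{Forster,HKLM,DKT,APS}, we put the inputs in radial isotropic position. Suppose that a proportion $D/p$ of them are much farther from the separating hyperplane than the others. These points can be classified by guessing about $D$ bits. Removing them and starting again costs about $p$ bits in total, which is no better than exhaustive search. We save a polynomial factor in two different ways, according to how the distances to the hyperplane are distributed.

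When many distances have comparable orders of magnitude, we split the data according to a very noisy Gaussian observation of each input. We prove that the conditional distributions then satisfy an approximate Stein identity, unless the data reveal a vector correlated with the normal of the hyperplane (Lemma~\ref{lem:gauss}). This identity separates the far points from the near ones.

When the distances are spread over many orders of magnitude, no analysis at a single scale suffices. For real inputs, there is also no bound on the range of scales that could serve as a potential. We show instead that either a cheap test finds a small region rich in far points, or the far points are essentially determined by a few sample points (Section~\ref{sec:steep}).

Several tools come from elsewhere. Decomposing a measure by a Gaussian observation is a form of Eldan's stochastic localization \cite{Eldan,EM}, and deducing anti-concentration from integration by parts belongs to Stein's method \cite{Stein}. Random contractions are standard in tensor decomposition \cite{BKS}, and simulating a channel by rejection sampling is standard in communication complexity \cite{HJMR}.

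Section~\ref{sec:setting} describes the problem and Section~\ref{sec:results} states the guarantees. The algorithm is given in Section~\ref{sec:comp}, and the proofs are gathered in Section~\ref{sec:proofs}.

\section{Setting}\label{sec:setting}

\subsection{Linear classification}

Let $P$ be a probability distribution on $\R^p\times\{-1,1\}$. The risk of a classifier $f:\R^p\to\{-1,1\}$ is $R(f)=P\{(x,y):f(x)\ne y\}$. With the convention $\sign(0)=1$, let
\[
\cF=\{x\mapsto\sign(\inr{w,x}+t):\ w\in\R^p,\ t\in\R\}.
\]
Let $\cF_k$ be the set of classifiers $h(f_1,\dots,f_k)$, where $f_1,\dots,f_k\in\cF$ and $h:\{-1,1\}^k\to\{-1,1\}$ is arbitrary. We often write $w(x)$ for $\inr{w,x}$. The symbol $\norm\cdot$ denotes the Euclidean norm of a vector and the Frobenius norm of a matrix or tensor. The letters $c,C$ denote positive absolute constants whose values may change.

\subsection{Corrupted datasets}

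A clean sample of size $N$ is drawn i.i.d.\ from $P$. An adversary inspects it and replaces the observations indexed by a set $\cO$ of its choice by arbitrary elements of $\R^p\times\{-1,1\}$. The algorithm receives the resulting data $(x_i,y_i)_{i\le N}$ and uses randomness independent of them. It knows neither $\cO$ nor $|\cO|$. We make no assumption on $P$.

\subsection{Model of computation and quoted results}

We count operations on real numbers: arithmetic, comparisons, square roots, exponentials, logarithms, and draws of uniform or Gaussian variables. Besides textbook inequalities, we use two results.

\medskip\noindent\textbf{Forster transform} (\cite{DTK}, in the form stated in \cite[Section~2]{APS}). Given $n$ nonzero points of $\R^p$, a randomized algorithm finds with high probability, in $\mathrm{poly}(n,p)$ operations, a subspace $V$ of dimension $d\ge1$ and an isomorphism $\Psi:V\to\R^d$ with the following properties. At least $nd/p$ of the points lie in $V$. If $X$ is uniform among the vectors $\Psi x/\norm{\Psi x}$ obtained from these points, then
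\begin{equation}\label{eq:forster}
\tfrac34 I\preceq d\,\E XX^\top\preceq\tfrac54 I.
\end{equation}
These properties can be checked, so repetition makes the failure probability at most $p^{-2}$. We extend $\Psi$ to an invertible map of $\R^p$.

\medskip\noindent\textbf{VC dimension} (\cite[Theorem~2.2]{GJ}). Consider classifiers with $m$ real parameters whose value at $x$ is a fixed function of the signs of $n$ polynomials of degree at most $r$ in $x$ and the parameters. They form a class of VC dimension $O(m\log(2nr))$.

\section{Theoretical guarantees}\label{sec:results}

\begin{Th}\label{thm:main}
There are an absolute constant $C_0$ and a randomized algorithm with the following property. Let $\eps,\delta\in(0,1/2)$ and
\[
N\ge\exp\bigl(C_0(p^{0.999}+\eps^{-C_0})\bigr)\log(1/\delta).
\]
For every distribution $P$ and every adversary, the algorithm uses at most $N^{C_0}$ operations and returns a classifier $\hat f$ such that, with probability at least $1-\delta$,
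\[
R(\hat f)\le\inf_{f\in\cF}R(f)+\eps+\frac{2|\cO|}{N}.
\]
Evaluating $\hat f$ at a point also takes at most $N^{C_0}$ operations.

The same holds with $\cF_k$ in place of $\cF$ when $N\ge\exp\bigl(C_0k(p^{0.999}+(k/\eps)^{C_0})\bigr)\log(1/\delta)$.
\end{Th}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proofmain}. The outlier term is the same as for ERM \cite[Theorem~1]{LLM}, and its factor $2$ cannot be improved for deterministic classifiers \cite{BEK}. The complexity remains $\exp(p^{1-c})$ when $k$ and $1/\eps$ are small powers of $p$. For comparison, the bound of \cite{APS} is better for constant $k$ and noiseless labels, but it is subexponential only for $k=O(\log p/\log\log p)$.

\begin{Remark}
The theorem is a statement about complexity, and the algorithm is not practical. We have not optimized the exponent $0.999$. Unlike ERM, the algorithm needs a subexponential number of observations, and $\hat f$ is not itself a half-space. A power of $1/\eps$ in the exponent is to be expected, since statistical query algorithms have complexity $p^{\Omega(1/\eps^2)}$ already for Gaussian inputs \cite{DKPZ}.
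\end{Remark}

Theorem~\ref{thm:main} follows from an approximation result in which labels play no role. A \emph{test} is the sign, in $\{-,0,+\}$, of a function $\inr{u,x}-t\norm{\Psi x}$, with $\Psi$ invertible. A function on $\R^p\setminus\{0\}$ is \emph{$M$-elementary} if it is the product of two factors: the indicator of a set defined by a Boolean formula of size at most $M$ in such tests, and a monomial of degree at most $M$ in the coordinates of some $\Psi x/\norm{\Psi x}$.

\begin{Th}\label{thm:dict}
There is an absolute constant $C_1$ with the following property. Let $\eps\in(0,1/2)$, $p\ge\eps^{-C_1}$ and $M=\exp(p^{0.999})$. Given nonzero points $x_1,\dots,x_N\in\R^p$, a randomized algorithm builds, in at most $N^{C_1}M$ operations, a dictionary of at most $M$ functions, all $M$-elementary. For every $w$ vanishing at none of the points, the span of the dictionary contains a function $g$ with $\max_i|g(x_i)|\le1$ and
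\[
\E\,\frac1N\sum_{i=1}^N\bigl|g(x_i)-\sign w(x_i)\bigr|\le5\eps .
\]
The expectation is over the randomness of the algorithm.
\end{Th}

The size of the dictionary depends neither on $N$ nor on the position of the points.

\section{Computation of the dictionary}\label{sec:comp}

We work under the hypotheses of Theorem~\ref{thm:dict}. We write $a\lesssim b$, or $a=\tilde O(b)$, when $a\le(\eps^{-1}\log p)^Cb$. The constant $C_1$ is chosen last. Hence $p$ is larger than any given absolute constant, and every factor hidden in this notation is at most $p^{0.0001}$.

\subsection{Trees and guides}

The algorithm grows a random tree. Every node has a \emph{cell}, which is a subset of $\R^p\setminus\{0\}$, and the cell of the root is the whole set. At a \emph{split}, the cells of the children partition the cell of the node. At a \emph{guess}, the children have the same cell as the node and carry different values of some auxiliary variable. Children are generated with fresh randomness. A node whose cell contains no sample point is not expanded. Every expanded node has at least two children, after adding an idle one if necessary. Passing through a node \emph{costs} the logarithm of its number of children.

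The tree does not depend on $w$. To analyze it for a given $w$, we use a \emph{guide}. This is a rule that knows $w$ and all that has been generated along the current path. It chooses a child at each guess, and it may \emph{stop} at a node and output a function on its cell. A point $X$, uniform in the sample and independent of the tree, follows the guide at guesses and its own cell at splits. Given its path so far, $X$ is uniform among the sample points of the current cell. Probabilities refer to both $X$ and the tree. The algorithm never has to compute a guide.

\subsection{Two building blocks}

A \emph{piece} is a cell whose sample points satisfy \eqref{eq:forster} after a Forster transform. Inside a piece we replace $x$ by $\Psi x/\norm{\Psi x}$ and transform $w$ accordingly, which preserves the sign of $w(x)$. The points are then unit vectors of $\R^d$. Let $\mu$ be $d$ times their empirical distribution, and put
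\[
\Phi_w(t)=\int\min\bigl(w(x)^2/t^2,1\bigr)\,d\mu(x),\qquad t>0 .
\]
This function is continuous and non-increasing, with limits $d$ at $0$ and $0$ at infinity.

The \emph{skeleton} of the piece consists of $p^{110}$ independent uniform draws from its sample points. Let $\nu$ be $d$ times the empirical distribution of the skeleton. By the VC inequality, with probability at least $0.99$,
\begin{equation}\label{eq:skeleton}
|\mu(B)-\nu(B)|\le p^{-50}\quad\text{for all Boolean combinations $B$ of four affine half-spaces.}
\end{equation}
Integrating over level sets gives the same bound for the integrals of $\min(w^2/t^2,1)$, of $u^2$ and of $u^2I\{|w|\ge t\}$, for any unit vector $u$. In particular $\frac12I\preceq\int xx^\top d\nu\preceq2I$.

Let $q(t)$ be $p^{-10}\lfloor p^{10}t\rfloor$, clipped to $[-p^{10},p^{10}]$. The first block says that about $\Phi_w(1)$ bits describe $w$ at scale $1$, however large $w$ may be.

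\begin{Lemma}[Lists]\label{lem:list}
Suppose that \eqref{eq:skeleton} holds and let $a\ge1$. In $N^Ce^{\tilde O(a)}$ operations, one can build a random list $\cU_a\subset\R^d$ of size $e^{\tilde O(a)}$ with the following property. For every $w$ with $\Phi_w(1)\le a$, with probability at least $0.9$, there are $u\in\cU_a$ and $v\in\R^d$ such that $\norm v^2\le40a$ and
\begin{equation}\label{eq:list}
|v(x)|\le1/4,\qquad q(u(x))=q(w(x)-v(x))
\end{equation}
at all skeleton points. The set $\cB$ where \eqref{eq:list} fails then satisfies $\P(X\in\cB)\le p^{-20}$.
\end{Lemma}

To \emph{read} at level $a$ is to guess $u\in\cU_a$ and split according to $u(x)\ge1/2$, $u(x)\le-1/2$ or neither. The guide stops with output $1$ in the first cell and $-1$ in the second. Where \eqref{eq:list} holds, this output is $\sign w(x)$, and every point with $|w(x)|\ge1$ stops. Suppose that the guide reads exactly on an event $E$. Then the reading has
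\begin{equation}\label{eq:read}
\text{expected cost}\ \lesssim a\,\P(E),\qquad \P(\text{stop})\ge\P(E,\ |w(X)|\ge1)-p^{-20},
\end{equation}
and its output is wrong with probability at most $p^{-20}$. Most of our work goes into finding, cheaply, an event $E$ of small probability that contains many points with $|w|\ge1$.

The second block is the approximate Stein identity.

\begin{Lemma}[Gaussian split]\label{lem:gauss}
Let $X$ be uniform among at most $N$ unit vectors of $\R^d$, $d\le p$. Let $u_0\in\R^d$, $p^{0.1}\le W\le p^2$, $1\le\Theta\le p$ and $s=(W\Theta^2)^{6/7}$. Put $\xi=\sqrt s\,X+G$, with $G$ an independent standard Gaussian vector. In $N^Ce^{Cs}$ operations, one can build a guess of a vector $u$ followed by a split, of total cost at most $Cs$, with the following property.

Let $w'$ satisfy $\norm{w'-u_0}^2\le W$ and $|w'(X)|\le p$. With probability at least $1-p^{-20}$, the guide can choose $u$ such that the variables
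\[
S=q(u(X)),\quad Z=S+\inr{w'-u,X},\quad \bar Z=\E[Z|S,\xi],\quad V=\operatorname{Var}(Z|S,\xi)
\]
satisfy $|Z-w'(X)|\le p^{-10}$ and the next two statements.
\begin{enumerate}
\item[(i)] Let $\phi'$ be the Fourier transform of an integrable function with compact support. Suppose that $|\phi^{(j)}|\le(\Theta/2)^j\psi$ for all $j\ge2$, where $0\le\psi\le1$. Then
\[
\bigl|\E[(Z-\bar Z)\phi(Z)]-\E[V\phi'(Z)]\bigr|\le\Theta^{-1}\E\psi(Z)+p^{-20}.
\]
\item[(ii)] For every event $\cE$ determined by $(S,\xi)$, the guide can mark cells of the split so that each sample point $x$ is marked with probability within $p^{-20}$ of $\P(\cE|X=x)$.
\end{enumerate}
\end{Lemma}

\subsection{The algorithm}

The tree is made of rounds, and a new round starts at every leaf of a round. In a piece of dimension $d$, put
\begin{gather*}
L=d^{1/600},\qquad K=8L^3,\qquad \kappa=\eps^2L^{-16},\\
\Theta_1=112\lceil20\log_2p\rceil,\qquad n_1=\lceil27\Theta_1K^2\rceil,\qquad \Theta_2=4/\kappa .
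\end{gather*}

\medskip\noindent\textbf{One round, started at a cell.}
\begin{enumerate}
\item Apply the Forster transform to the sample points of the cell, and set aside those in the returned subspace. Do this $p$ times, or until no point remains. Split the cell into these pieces and a remainder, where the round ends.
\item In each piece, draw the skeleton and the lists $\cU_a$, for all powers of two $1\le a\le2p^{599/600}$.
\item If $d>p^{599/600}$, guess one of the following moves and perform it.
\begin{itemize}
\item[(F1)] Guess a power of two $a\in[L^{79},2d/L]$ and $u\in\cU_a$. Split off the cell $A_0=\{|u|\le1\}$. In $A_0$, perform $n_1$ nested Gaussian splits with $u_0=Ku$, $W=40K^2a$ and $\Theta=\Theta_1$.
\item[(F2)] Do the same with a single Gaussian split and $\Theta=\Theta_2$.
\item[(S1)] Draw $\lfloor d/4\rfloor$ independent pairs $(X_l',t_l)$, with $X_l'$ uniform in the piece and $t_l$ uniform in $[0,1]$. Split according to the first $l$, if any, with $\inr{x,X_l'}^2\ge t_l$.
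\item[(S2)] Guess a skeleton point $x_0$ and split off $B(x_0)=\{x:|\inr{x,x_0}|\ge10^{-5}L^{-170}\}$.
\item[(S3)] Guess two sets $J,J'$ of at most $L^7$ skeleton points. Among the $J$-admissible vectors $u$ with $|u|\le2$ on $J'$, if any, take one that maximizes $\nu(|u|\ge L^{171})$. Split off $\{|u|\ge L^{171}\}$.
\end{itemize}
\item Before step 3, and after each of its splits, guess whether to continue the move, to end the round, or to read at a guessed level $a$ and then end the round.
\end{enumerate}
To define admissibility, let $D=L^{170}$, let $a$ be the power of two in $[D,2D)$, and write $F_u=\{|u|>2\}$. A vector $u$ is \emph{$J$-admissible} if $u\in\cU_a$ and
\begin{equation}\label{eq:adm}
\nu(F_u)\le2D,\qquad\int_{F_u^c}u^2\,d\nu\le600D,\qquad\int_{F_u}y^2\,d\nu\le\frac{\norm y^2}{100}\quad\text{for all }y\in J^\perp .
\end{equation}

\subsection{Convergence and complexity}

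The key property is that the cost of a round is small compared with the probability of stopping in it.

\begin{Prop}\label{prop:round}
There is $\rho\lesssim p^{599/600}$ with the following property. For every starting cell and every $w$ vanishing at no sample point, some guide for one round satisfies
\[
\E[\mathrm{cost}]\le\rho\,\P(\mathrm{stop}),\qquad
\E\bigl[|\mathrm{output}(X)-\sign w(X)|\,I\{\mathrm{stop}\}\bigr]\le4\eps\,\P(\mathrm{stop}).
\]
Its outputs are polynomials of degree at most $p^{3/4}$ in $\Psi x/\norm{\Psi x}$, where $\Psi$ is the map of the current piece. They are bounded by $1$ at the sample points of their cells.
\end{Prop}

Proposition~\ref{prop:round} is proved in Sections~\ref{sec:cases} to~\ref{sec:steep}. In moves (F1) and (F2) we have $W\Theta^2\lesssim dL^{37}$, so $s\lesssim d^{6/7}L^{32}\le d/L$. We may therefore increase $\rho$, keeping $\rho\lesssim p^{599/600}$, so that every node has at most $e^\rho$ children. We may also assume that they are generated in $N^Ce^\rho$ operations, and that each is cut out of its parent by a formula of size at most $e^\rho$ in tests.

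The algorithm keeps the nodes whose path from the root costs at most $\rho/\eps$. These have depth at most $2\rho/\eps$. At each depth the numbers $e^{-\mathrm{cost}}$ sum to at most $1$, so at most $(1+2\rho/\eps)e^{\rho/\eps}$ nodes are kept. The dictionary consists of the constant $1$ and, for each kept node inside a piece, of the indicator of its cell multiplied by each monomial of degree at most $p^{3/4}$ in $\Psi x/\norm{\Psi x}$. Its size is $\exp(\tilde O(p^{599/600}))\le M$. Its functions are $M$-elementary, and it is built in $N^CM$ operations.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

We treat $\cF_k$, which contains $\cF$ for every $k\ge1$. Let $\eps'=\eps/(9k)$. Append a coordinate equal to $1$ to the inputs, and then zeros until the dimension is at least $(\eps')^{-C_1}$. Theorem~\ref{thm:dict} applies with accuracy $\eps'$ and $\log M\le C(p^{0.999}+(k/\eps)^C)$.

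Write $\hat R$ for the empirical risk on the corrupted data. Fix $f^*=h(f_1,\dots,f_k)$ with $R(f^*)\le\inf_{\cF_k}R+\eps'$. After a small increase of its intercept, each $f_j$ agrees on the data with $\sign w_j$ for some $w_j$ vanishing at no data point. Substitute the approximations of Theorem~\ref{thm:dict} in the multilinear extension of $h$. On $[-1,1]^k$ this extension is bounded by $1$ and is $1$-Lipschitz in each variable. We obtain a function $g^*$ in the span of the products of $k$ dictionary elements, with $|g^*(x_i)|\le1$. By Markov's inequality, with probability at least $1/2$,
\[
\frac1N\sum_i|g^*(x_i)-y_i|\le2\hat R(f^*)+10k\eps'.
\]
The left side is a convex $1$-Lipschitz function of $g^*$ for the empirical $L^2$ norm, and $g^*$ has norm at most $1$. Hence $O(1/\eps'^2)$ subgradient steps in this span give a function $g$ with $N^{-1}\sum_i|g(x_i)-y_i|\le2\hat R(f^*)+12k\eps'$. For $t$ uniform in $[-1,1]$, we have $\P(\sign(g(x_i)-t)\ne y_i)\le|g(x_i)-y_i|/2$. The best threshold therefore gives empirical risk at most $\hat R(f^*)+6k\eps'$. Repeat the construction $\lceil\log_2(2/\delta)\rceil$ times and keep the classifier $\hat f$ of smallest empirical risk. It satisfies this bound with probability at least $1-\delta/2$.

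Let $\cG$ be the class of thresholded linear combinations of the $k$-fold products of $M$ arbitrary $M$-elementary functions. It contains $\hat f$ and does not depend on the data. We claim that its VC dimension is at most $M^{Ck}$. There are at most $\exp(M^C)$ choices of formulas and monomials. Fix one, which leaves at most $M^{Ck}$ real parameters. After clearing denominators, the value at $x$ is determined by the signs of at most $\exp(M^C)$ expressions. These are polynomial in $x$, the parameters and at most $M^C$ square roots $\norm{\Psi x}$. The sign of $\alpha+\beta\sqrt\gamma$, for $\gamma>0$, is determined by the signs of $\alpha$, $\beta$ and $\alpha^2-\beta^2\gamma$. Eliminating the roots one at a time leaves $\exp(M^C)$ polynomials of degree at most $k\exp(M^C)$. The claim follows from \cite{GJ} and Sauer's lemma.

By the VC inequality and the lower bound on $N$, with probability at least $1-\delta/2$, the risk and the clean empirical risk differ by at most $\eps'$ on $\cG\cup\{f^*\}$. Corruption changes each empirical risk by at most $|\cO|/N$. Thus $R(\hat f)\le\inf_{\cF_k}R+(6k+3)\eps'+2|\cO|/N$, as required. \qed

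\subsection{Proof of Theorem~\ref{thm:dict}}

The size and running time were bounded in Section~\ref{sec:comp}. In the untruncated tree, use the guide of Proposition~\ref{prop:round} in each round until it stops. Let $\sigma_j$ be the probability of stopping in round $j$. The expected cost paid in round $j$ is at most $\rho\sigma_j$, so the expected total cost is at most $\rho$. Every round costs at least $\log2$, so the guide stops almost surely. Its expected error is at most $4\eps\sum_j\sigma_j=4\eps$.

The nodes where the guide stops have disjoint cells. Let $g$ be the output on those that the algorithm keeps, and $0$ elsewhere. Then $g$ lies in the span of the dictionary and is bounded by $1$ on the sample. By Markov's inequality, $X$ stops at a discarded node with probability at most $\eps$. \qed

\subsection{Proof of Lemma~\ref{lem:list}}

Draw $m=\lceil Cd\log p\rceil$ independent points $z_1,\dots,z_m$ from the piece, and let $\Sigma=\frac dm\sum_iz_iz_i^\top$. By the matrix Chernoff and Markov inequalities, with probability at least $0.9$,
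\[
\Sigma\succeq\tfrac12I,\qquad\frac dm\sum_i\min(w(z_i)^2,1)\le20a .
\]
At most $Ca\log p$ indices then have $|w(z_i)|>1$. Let
\[
v=\Sigma^{-1}\frac dm\sum_{i:\,|w(z_i)|\le1}w(z_i)z_i .
\]
This is the least-squares fit to the values $w(z_i)I\{|w(z_i)|\le1\}$. Hence $v^\top\Sigma v\le20a$ and $\norm v^2\le40a$. Moreover, $w-v$ lies in the span of the vectors $\Sigma^{-1}z_i$ with $|w(z_i)|>1$.

As in the perceptron algorithm, while some skeleton point $x$ has $|v(x)|>1/4$, replace $v$ by $v-v(x)x$. Each step lowers $\norm v^2$ by at least $1/16$, so there are at most $640a$ steps. At the end, $w-v$ lies in the span of at most $Ca\log p$ vectors taken among the $\Sigma^{-1}z_i$ and the skeleton points.

There are $e^{\tilde O(a)}$ such spans. In each of them, the values of $q(u(x))$ on the skeleton are constant as $u$ ranges over a face of an arrangement of $p^C$ hyperplanes. An arrangement of $n\ge2$ hyperplanes in dimension $r$ has $n^{O(r)}$ faces, and one point of each can be found in $\mathrm{poly}(r)\,n^{O(r)}$ operations. Let $\cU_a$ contain one point of each face of each span. The point in the face of $w-v$ satisfies \eqref{eq:list} on the skeleton. Finally, $\cB$ is a union of at most $3p^{20}$ sets covered by \eqref{eq:skeleton}, each of $\nu$-measure zero. \qed

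\subsection{Proof of Lemma~\ref{lem:gauss}}

We first show that a tensor taking a large value at $v$ helps to guess $v$.

\begin{Lemma}\label{lem:tensor}
Let $T\ne0$ be a $k$-linear form on $\R^d$. Suppose that $\norm v\le1$, $B\ge1$ and $T[v,\dots,v]^2\ge B^{-k}\norm T^2$. Draw $i$ uniformly in $\{1,\dots,k\}$, independent standard Gaussian vectors $g_1,\dots,g_k$, and a uniform sign. Let $h=\pm T[g_1,\dots,g_{i-1},\,\cdot\,,g_{i+1},\dots,g_k]\in\R^d$. Then $\inr{h,v}>\norm h/(2\sqrt B)$ with probability at least $e^{-CkB}$.
\end{Lemma}

\begin{proof}
Let $\P_i$ be the law under which $g_1,\dots,g_i$ are shifted by $\sqrt{2B}\,v$, and let $r_i=\E_iT[g_1,\dots,g_k]^2$. Then $r_0=\norm T^2$ and $r_k\ge(2B)^kT[v,\dots,v]^2\ge2^kr_0$. For the vector $h$ associated with the index $i$,
\[
r_{i-1}=\E_{i-1}\norm h^2,\qquad r_i=r_{i-1}+2B\,\E_{i-1}\inr{h,v}^2 .
\]
Choose $i$ with $r_i\ge2r_{i-1}>0$, so that $\E_{i-1}\inr{h,v}^2\ge r_{i-1}/(2B)$. The event $\Omega=\{\inr{h,v}^2>\norm h^2/(4B)\}$ then satisfies $\E_{i-1}[\norm h^2I_\Omega]\ge r_{i-1}/(4B)$. Gaussian hypercontractivity gives $\E_{i-1}\norm h^4\le9^kr_{i-1}^2$. By Cauchy--Schwarz, $\P_{i-1}(\Omega)\ge9^{-k}(4B)^{-2}$. The likelihood ratio $d\P_{i-1}/d\P_0$ has second moment at most $e^{2Bk}$, so $\P_0(\Omega)\ge e^{-2Bk}\P_{i-1}(\Omega)^2$. Choosing the index and the sign loses a further factor $2k$.
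\end{proof}

Put $\Gamma=W\Theta^2$, $\beta=\Gamma/s=\Gamma^{1/7}$ and $b=C\Gamma^{3/7}$, with $C$ large enough.

\paragraph{An exact identity.} Fix $u$ such that $v=w'-u$ satisfies $\norm v^2\le W$, and put $\bar v=v/\sqrt W$. Then $|u(X)|\le2p$, so $|Z-w'(X)|\le p^{-10}$. Let $m(S,\xi)=\E[X|S,\xi]$. It is the average of the sample points with the given value of $S$, weighted by $e^{\sqrt s\inr{x,\xi}}$. Thus $\norm m\le1$ and $\nabla_\xi m=\sqrt s\operatorname{Cov}(X|S,\xi)$.

Let $H_j$ be the Hermite tensors, defined by $e^{\inr{a,g}-\inr{a,a}/2}=\sum_j\inr{H_j(g),a^{\otimes j}}/j!$. This expansion holds in Gaussian $L^2$ for complex $a$, with bilinear brackets. Define
\[
T_j(x)=\frac{\Gamma^{(j+1)/2}}{s^{j/2}\,j!}\,\E[m(S,\xi)\otimes H_j(G)\,|\,X=x],\qquad
c_j(x)=\Theta^{-(j+1)}T_j(x)[\bar v,\dots,\bar v].
\]
The tensors $T_j(x)$ depend on $u$ but not on $w'$. Bessel's inequality gives
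\begin{equation}\label{eq:bessel}
\norm{T_j(x)}^2\le\Gamma\beta^j/j!\,.
\end{equation}
We have $c_0(X)=\E[v(m)|X]$ and, by Gaussian integration by parts, $c_1(X)=\E[V|X]$. For real $\theta$, the variable
\[
\exp\Bigl(i\theta S+\frac{i\theta\,v(\xi)}{\sqrt s}+\frac{\theta^2\norm v^2}{2s}\Bigr)
=e^{i\theta Z}\sum_{j\ge0}\frac{(i\theta)^j}{s^{j/2}j!}\inr{H_j(G),v^{\otimes j}}
\]
is a function of $(S,\xi)$, so it is orthogonal to $v(X-m)=Z-\bar Z$. Conditioning on $X$ gives $\E[v(X)e^{i\theta Z}]=\sum_{j\ge0}(i\theta)^j\E[c_j(X)e^{i\theta Z}]$. Since $\E(Z-\bar Z)=0$, this reads
\[
\E\Bigl[(Z-\bar Z)\frac{e^{i\theta Z}-1}{i\theta}\Bigr]=\E[Ve^{i\theta Z}]+\sum_{j\ge2}(i\theta)^{j-1}\E[c_j(X)e^{i\theta Z}].
\]
By \eqref{eq:bessel}, the series converges uniformly for bounded $\theta$. Integrating in $\theta$ against the function whose transform is $\phi'$ yields
\begin{equation}\label{eq:stein}
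\E[(Z-\bar Z)\phi(Z)]=\E[V\phi'(Z)]+\sum_{j\ge2}\E[c_j(X)\phi^{(j)}(Z)].
\end{equation}

Call $u$ \emph{good} if $\norm{\bar v}\le1$ and $\P(|T_j(X)[\bar v,\dots,\bar v]|>1)\le e^{-b}$ for every $j\ge2$. By \eqref{eq:bessel}, $\norm{T_j(x)}\le(\Gamma e^\beta)^{1/2}\le e^{b/2}$. For a good $u$, the last term of \eqref{eq:stein} is therefore at most
\[
\sum_{j\ge2}2^{-j}\Theta^{-1}\bigl(\E\psi(Z)+e^{-b/2}\bigr)
\]
in absolute value. This proves (i) for good $u$.

\paragraph{Guessing a good vector.} Define a random walk started at $u_0$. From $u$, draw $j$ uniformly among the integers in $[2,b]$ and $x$ uniformly among the sample points. Estimate $T_j(x)$ by averaging over $p^{Cb}$ draws of $G$. Since $\E\norm{H_j(G)}^2\le j!\,d^j$, the estimate $\hat T$ satisfies $\norm{\hat T-T_j(x)}\le1/2$ with probability at least $1/2$. Draw $h$ from $\hat T$ as in Lemma~\ref{lem:tensor}, and move to $u+\sqrt{W/(4b)}\,h/\norm h$, or stay at $u$ if $h=0$. This walk does not use $w'$.

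Suppose that $\norm{\bar v}\le1$ and that $u$ is not good, as witnessed by some $j\ge2$. If $|T_j(x)[\bar v,\dots,\bar v]|>1$ and the estimate is accurate, then $|\hat T[\bar v,\dots,\bar v]|\ge1/2$ and $\norm{\hat T}\le\frac32\norm{T_j(x)}$. Lemma~\ref{lem:tensor} then applies with $k=j+1$ and $B=(9\Gamma\beta^j/j!)^{1/(j+1)}\ge1$. Because $j\ge2$,
\[
(j+1)B\le C\beta\,(\Gamma/\beta)^{1/(j+1)}\le C\beta\,(\Gamma/\beta)^{1/3}\le b .
\]
In particular $j\le b$, so the walk can draw this $j$. Altogether, with probability at least $e^{-Cb}$, the step has $\inr{h,\bar v}>\norm h/(2\sqrt b)$. Such a step lowers $\norm{\bar v}^2$ by more than $1/(4b)$.

Initially $\norm{\bar v}\le1$. The walk therefore visits a good vector within $\lceil4b\rceil$ steps with probability at least $e^{-Cb^2}\ge e^{-Cs}$. The guess ranges over all vectors visited by $e^{C's}$ independent walks of this length. For $C'$ large enough, it contains a good vector with probability at least $1-p^{-20}$.

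\paragraph{The split.} Draw $\lceil e^{3s}\rceil$ independent pairs $(\xi_l,t_l)$, with $\xi_l$ standard Gaussian and $t_l$ uniform in $[0,1]$. Let $l(x)$ be the first index, if any, with
\[
\exp(\sqrt s\inr{x,\xi_l}-s/2)\ge t_le^{2s}.
\]
Split according to $(q(u(x)),l(x))$. This costs at most $Cs$, and the cells are defined by tests.

The left side above is the density of $\xi$ given $X=x$, with respect to the standard Gaussian law. Under the law of $\xi$ given $X=x$, it exceeds $e^{2s}$ with probability at most $e^{-s}$. An accepted $\xi_l$ has a density proportional to this one truncated at $e^{2s}$, and each index is accepted with probability at least $e^{-2s}/2$. Hence $\xi_{l(x)}$ is within $2e^{-s}\le p^{-20}$ of the law of $\xi$ given $X=x$, in total variation. Marking the cells with $(S,\xi_l)\in\cE$ proves (ii). \qed

\subsection{Proof of Proposition~\ref{prop:round}: reduction to two cases}\label{sec:cases}

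Each successful Forster transform sets aside at least a fraction $1/p$ of the remaining points. So $X$ falls in a piece with probability at least $1/2$. In each piece we use \eqref{eq:skeleton}, and we use Lemma~\ref{lem:list} for at most two multiples of $w$, which are determined by $w$ and $\mu$. All these succeed with probability at least $1/2$. If they do not, the guide ends the round at once. Up to this point the cost is $O(\log p)$.

It therefore suffices to work in one piece, conditionally on these successes, and to find a guide with error at most $4\eps\,\P(\mathrm{stop})$ and
\begin{equation}\label{eq:goal}
\P(\mathrm{stop})\ge c\,p^{-599/600},\qquad\E[\mathrm{cost}]\lesssim p^{599/600}\,\P(\mathrm{stop}).
\end{equation}
When the guide stops only by reading, its error is at most $2p^{-20}$, so the error bound follows from \eqref{eq:goal}. We may multiply $w$ by any nonzero number, changing the sign of the outputs if that number is negative.

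If $d\le p^{599/600}$, scale $w$ so that $|w|\ge1$ at all sample points, and read at a level $a\in[d,2d)$. Then \eqref{eq:read} gives \eqref{eq:goal}.

Assume from now on that $d>p^{599/600}$, so that $L$ is large. Note that $d/L\le p^{599/600}$, and write $\Phi=\Phi_w$. From the definition of $\Phi$,
\begin{equation}\label{eq:Phi}
\mu(|w|\ge t)\le\Phi(t),\qquad\Phi(\lambda t)\le\mu(|w|>t)+\Phi(t)/\lambda^2\quad(\lambda\ge1).
\end{equation}
Call $w$ \emph{flat} if there is $t$ with $\Phi(t)\ge L^{80}$ and $\Phi(L^2t)\le\Phi(t)/L$. Otherwise call it \emph{steep}.

\subsection{Proof of Proposition~\ref{prop:round}: the flat case}

Let $t$ witness flatness, and let $\tau$ maximize $\tau\Phi(\tau)$ on $(0,t]$. Put $D=\Phi(\tau)\ge L^{80}$. Since $\Phi(\tau/2)\le2D$, \eqref{eq:Phi} gives $\mu(|w|>\tau/2)\ge D/2$. Also $\Phi(L^3\tau)\le D/L$. Indeed, this follows from maximality if $L\tau\le t$, and from $L^3\tau>L^2t$ otherwise. Rescale $w$ so that $\tau=8$, and change its sign if necessary. We obtain
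\begin{equation}\label{eq:flat}
\mu(w>4)\ge D/4,\qquad\Phi(1)\le64D,\qquad\Phi(K)\le D/L .
\end{equation}

Apply Lemma~\ref{lem:list} to $w/K$, with $a\in[D/L,2D/L)$, and let $u,v,\cB$ be given by the lemma. The guide chooses these $a$ and $u$ in move (F1) or (F2), at cost $\lesssim D/L$. Put $w'=K(u+v)$. Then $\norm{w'-Ku}^2\le W\le CL^5D$, and $W\ge L^{85}\ge p^{0.1}$. On $A_0=\{|u|\le1\}$ we have $|w'|\le K+\sqrt W\le p$. Thus Lemma~\ref{lem:gauss} applies in every cell contained in $A_0$. By \eqref{eq:list}, its variable $Z$ satisfies
\begin{equation}\label{eq:Z}
|Z|\le2p\ \text{ on }A_0,\qquad|Z-w(X)|\le p^{-9},\quad|w(X)|\le2K\ \text{ on }A_0\setminus\cB .
\end{equation}
Outside $A_0\cup\cB$ we have $|w|\ge K/2$. Hence $\mu(A_0^c)\le4\Phi(K)+1\le D/8$, which gives
\begin{equation}\label{eq:A0}
\P(A_0)\ge7/8,\qquad\P(A_0,\ w>4)\ge D/(8d).
\end{equation}

\paragraph{Few far points: $D\le d/L^{12}$.} The guide chooses (F1). We need a smooth step whose derivatives are all tiny to the left of $2$. Let $k=\lceil20\log_2p\rceil$ and $F(t)=(\sin t/t)^{2k}$, so that $\int F\ge1/k$. Bernstein's inequality for functions of exponential type gives $|F^{(i)}|\le(2k)^i$. For $|t|\ge7$, we claim that
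\[
|F^{(i)}(t)|\le(4k)^i2^{-k}.
\]
For $i>k$, this follows from Bernstein's bound. For $i\le k$, it follows from Cauchy's estimate, since $|F|\le9^{-k}$ on the complex unit disc centered at $t$. Define
\[
\phi(z)=\frac{\int_{-\infty}^{14(z-5/2)}F}{\int F},\qquad\psi(z)=\begin{cases}1&\text{if }z\ge2,\\p^{-20}&\text{if }z<2.\end{cases}
\]
Then $\phi\ge0$, $\phi\ge1/2$ on $[3,\infty)$, and $|\phi^{(j)}|\le(\Theta_1/2)^j\psi$ for all $j\ge0$. The spectrum of $\phi'$ is compact, so Lemma~\ref{lem:gauss}(i) applies.

Consider one Gaussian split in a cell $A\subset A_0$, and write $\P_A,\E_A$ for probability and expectation in that cell. Let $Q=\E_A[Z^2|S,\xi]=\bar Z^2+V$ and $\cE=\{Q\ge\Theta_1^{-2}\}$. By Lemma~\ref{lem:gauss}(i),
\begin{align*}
\E_A[Z\phi(Z)]&\le\E_A\bigl[(\sqrt Q+\Theta_1Q+\Theta_1^{-1})\psi(Z)\bigr]+p^{-20}\\
&\le\E_A\bigl[(3\Theta_1^{-1}+3\Theta_1QI_\cE)\psi(Z)\bigr]+p^{-20}.
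\end{align*}
By \eqref{eq:Z}, we have the three bounds
\begin{gather*}
Z\phi(Z)\ge I\{w>4\}-I_\cB-p^{-18},\qquad\psi(Z)\le I\{w\ge1\}+I_\cB+p^{-20},\\
Q\le9K^2+4p^2\,\P_A(\cB|S,\xi).
\end{gather*}
Let the guide mark cells according to $\cE$, as in Lemma~\ref{lem:gauss}(ii), and mark none if the lemma fails. Since $n_1\ge27\Theta_1K^2$, we get
\begin{equation}\label{eq:onestep}
\P_A(w>4)\le\frac3{\Theta_1}\P_A(w\ge1)+n_1\P_A(\text{marked},\ w\ge1)+p^3\bigl(\P_A(\cB)+p^{-20}\bigr).
\end{equation}
By Markov's inequality, we also have $\P_A(\text{marked})\le\Theta_1^2\E_AZ^2+p^{-20}$.

The guide reads in marked cells and continues the move in the others. Let $E_i$ be the event that $X$ is marked at the $i$-th split. Let $E$ be the union of these disjoint events, and put $\gamma=\P(E,\ w\ge1)$. Averaging \eqref{eq:onestep} over the cells still unmarked before the $i$-th split, and using \eqref{eq:flat} and \eqref{eq:A0}, we find
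\[
\frac D{8d}-\gamma\le\frac{192D}{\Theta_1d}+n_1\P(E_i,\ w\ge1)+2p^{-17}.
\]
Averaging over $i\le n_1$ turns the middle term on the right into $\gamma$. As $\Theta_1$ is large, $\gamma\ge D/(20d)$.

Next, $\E[w(X)^2I\{|w|\le2K\}]\le4K^2\Phi(K)/d\le CL^5D/d$. With \eqref{eq:Z}, this gives $\P(E)\lesssim n_1L^5D/d\lesssim L^{11}D/d$. The guide reads at a level $a\in[64D,128D)$. By \eqref{eq:read}, it stops with probability at least $cD/d$. Its expected cost is
\[
\lesssim\frac DL+L^6(L^5D)^{6/7}+\frac{L^{11}D^2}{d}\le\frac{3D}L,
\]
because $L^{80}\le D\le d/L^{12}$. This proves \eqref{eq:goal}.

\paragraph{Many far points: $D>d/L^{12}$.} The guide chooses (F2). In this paragraph, probabilities are conditional on $A_0$. Apply Lemma~\ref{lem:gauss}(i) with $\psi=1$ and
\[
\phi(z)=\int_0^{z/\kappa}(\sin t/t)^2\,dt .
\]
We have $|\phi|\le\pi/2$ and $|\phi^{(j)}|\le(2/\kappa)^j$ for $j\ge1$. Moreover $\phi'\ge0$ everywhere, and $\phi'\ge1/(2\kappa)$ on $[-\kappa,\kappa]$. Since $\E|Z-\bar Z|\le7K$ by \eqref{eq:Z}, we obtain
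\[
\E[V\,I\{|Z|\le\kappa\}]\le30\kappa K .
\]
Let $\alpha=\P(|Z|\le\kappa\,|\,S,\xi)$ and $\alpha'=\P(Z\ge3\,|\,S,\xi)$. A variance is half the mean squared difference of two independent copies, so $V\ge\alpha\alpha'$. Therefore $\E[\alpha^2\alpha']\le30\kappa K$. For $\cE=\{\alpha\le\eps\}$, it follows that
\[
\P(\cE)\ge\E\alpha'-\frac{30\kappa K}{\eps^2}\ge\frac D{8d}-2p^{-20}-240L^{-13}\ge\frac D{10d},\qquad\P(\cE,\ |Z|\le\kappa)\le\eps\,\P(\cE).
\]

The guide marks cells according to $\cE$ and stops there. To define its output, use Jackson's theorem on the interval $|z|\le K+\sqrt W$. It gives a polynomial $\chi$, bounded by $1$ on this interval and within $\eps$ of $\sign z$ on its part where $|z|\ge\kappa/2$. Its degree is $O((K+\sqrt W)/(\kappa\eps))\lesssim L^{19}\sqrt d$, hence at most $p^{3/4}$. The output is $\chi(w'(x))$.

If $X\notin\cB$ and $|Z|>\kappa$, then $w'(X)$ has the sign of $w(X)$ and $|w'(X)|\ge\kappa/2$. The error is thus at most $3\eps\,\P(\mathrm{stop})+Cp^{-20}\le4\eps\,\P(\mathrm{stop})$. The cost is $\lesssim D/L+d^{6/7}L^{32}\le2D/L$, and $\P(\mathrm{stop})\ge cD/d$. With \eqref{eq:A0}, this proves \eqref{eq:goal}.

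\subsection{Proof of Proposition~\ref{prop:round}: the steep case}\label{sec:steep}

Put $D=L^{170}$ and scale $w$ so that $\Phi(1)=D$. By steepness and induction, $\Phi(L^{2i})\ge L^{170-i}$ for $i\le90$. Apply steepness and \eqref{eq:Phi} once more, at $t=L^{180}$ with $\lambda=L^2$. This gives
\begin{equation}\label{eq:far}
\mu(|w|>L^{180})\ge L^{79}/2 .
\end{equation}
Let $H=\{|w|\ge1\}$ and $\Sigma_H=\int_Hxx^\top d\nu$. We have $\mu(H)\le D$ and $\nu(H)\le2D$. In each of the three subcases below, the guide marks an event $E$ and reads on it at the level $a\in[D,2D)$.

\paragraph{First subcase: $\norm{\Sigma_H}^2\ge L$.} The guide chooses (S1) and marks the cells whose $X_l'$ lies in $H$. By \eqref{eq:forster}, a given point accepts each index with probability at most $2/d$. So it rejects all indices before $l$ with probability at least $1/2$. Using \eqref{eq:skeleton}, we get
\[
\P(E\cap H)\ge\frac{\lfloor d/4\rfloor}{2d^2}\iint_{H\times H}\inr{x,x'}^2\,d\mu\,d\mu\ge\frac{cL}d,\qquad\P(E)\le\frac d4\cdot\frac2d\,\P(H)\le\frac Dd .
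\]
By \eqref{eq:read}, the expected cost is $\lesssim1+D^2/d\le2$, and \eqref{eq:goal} follows.

\paragraph{Second subcase: $\nu(H\cap B(x_0))\ge L$ for some skeleton point $x_0$.} The guide chooses (S2) and marks $E=B(x_0)$. Then $\P(E\cap H)\ge cL/d$. By \eqref{eq:forster} and Markov's inequality, $\P(E)\le CD^2/d$. The expected cost is $\lesssim1+D^3/d\le2$, and \eqref{eq:goal} follows.

\paragraph{Third subcase: neither condition holds.} We show that (S3) succeeds. Until its last paragraph, the argument takes place on the skeleton.

\medskip\noindent\emph{Choice of $J$.} We claim that there is a set $J$ of $r\le CL^3$ skeleton points such that
\begin{equation}\label{eq:J}
\int_Hy^2\,d\nu\le\norm y^2/100\qquad\text{for all }y\in J^\perp .
\end{equation}
Let $y$ be a unit vector with $y^\top\Sigma_Hy>1/100$. Then
\[
10^{-4}\le\norm{\Sigma_Hy}^2=\iint_{H\times H}y(x)y(x')\inr{x,x'}\,d\nu\,d\nu .
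\]
The pairs with $x'\notin B(x)$ contribute at most $10^{-5}D^{-1}(\int_H|y|\,d\nu)^2\le4\cdot10^{-5}$. By Cauchy--Schwarz, the other pairs contribute at most
\[
\norm{\Sigma_H}\Bigl(\int_Hy(x)^2\int_{H\cap B(x)}y(x')^2\,d\nu(x')\,d\nu(x)\Bigr)^{1/2}\le\sqrt L\,\bigl(2L\max_Hy^2\bigr)^{1/2}.
\]
Hence some $x\in H$ has $y(x)^2\ge c/L^2$.

Build $J$ greedily. Let $\Pi$ be the projection on $J^\perp$, and put $\Sigma=\Pi\Sigma_H\Pi$. If $\Sigma$ has a unit eigenvector $y$ with eigenvalue above $1/100$, add the corresponding point $x$ to $J$. With $e=\Pi x/\norm{\Pi x}$, this lowers $\norm\Sigma^2$ by at least $\norm{\Sigma e}^2\ge10^{-4}\inr{y,e}^2\ge c/L^2$. Initially $\norm\Sigma^2<L$, so the claim follows.

\medskip\noindent\emph{Choice of $J'$.} Put $\norm f_*^2=\int_{H^c}f^2\,d\nu$. Call a $J$-admissible vector $u$ \emph{bad} if $\norm u_*\ge LD$. We claim that there is a set $J'\subset H^c$ of at most $L^7$ skeleton points such that every bad $u$ has $\max_{J'}|u|>2$. The list $\cU_a$ is far too long for a union bound. The point is that, once normalized, bad vectors are nearly determined by $r$ coordinates.

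Let $\cH$ be the space of linear functions restricted to $H^c$, with norm $\norm\cdot_*$. Let $\cH_1$ be the image of $J^\perp$ in $\cH$, and let $\cH_0$ be its orthogonal complement. Then $\dim\cH_0\le r$. For $y\in J^\perp$, \eqref{eq:J} gives $\norm y\le2\norm y_*$. With \eqref{eq:adm}, we get for every $J$-admissible $u$
\begin{equation}\label{eq:H1}
\max_x|y(x)|\le2\norm y_*,\qquad\norm{yI_{F_u}}_*\le\norm y_*/5\qquad(y\in\cH_1).
\end{equation}
Let $\ell(x)$ be the sum of the squares at $x$ of an orthonormal basis of $\cH_0$. Then $\int_{H^c}\ell\,d\nu\le r$, and $|f(x)|\le\norm f_*\sqrt{\ell(x)}$ for $f\in\cH_0$.

For a bad $u$, write $f=u/\norm u_*=f_0+f_1$ with $f_i\in\cH_i$. Put $\eta=\sqrt{600D}/(LD)$. By \eqref{eq:adm}, $\norm{fI_{F_u^c}}_*\le\eta$. Splitting $\inr{f,f_1}_*$ over $F_u^c$ and $F_u$ gives $\norm{f_1}_*^2\le(\eta+1/5)\norm{f_1}_*$. Thus $\norm{f_1}_*\le1/4$. In particular there is no bad vector if $\cH_0=\{0\}$, and we may assume otherwise. Let
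\[
\Lambda_u=\bigl\{x\in H^c:\ |f(x)|\ge20\eta+2\eta\sqrt{\ell(x)}\bigr\}.
\]
Since $\nu(F_u)\le2D$, we have $\norm{fI_{\Lambda_u^c}}_*^2\le\eta^2(1+1600D+8r)\le1/16$. Hence $\norm{f_0I_{\Lambda_u}}_*\ge1-\frac14-\frac14$, and since $f_0^2\le\ell$,
\begin{equation}\label{eq:hit}
\int_{\Lambda_u}\ell\,d\nu\ge1/4 .
\end{equation}

Let $u'$ be another bad vector, with decomposition $f'=f_0'+f_1'$, and suppose that $\norm{f_0-f_0'}_*\le\eta$. Let $\Omega=(F_u\cup F_{u'})^c$. By \eqref{eq:H1},
\[
\tfrac35\norm{f_1-f_1'}_*\le\norm{(f_1-f_1')I_\Omega}_*\le\norm{fI_\Omega}_*+\norm{f'I_\Omega}_*+\norm{f_0-f_0'}_*\le3\eta .
\]
Therefore $|f(x)-f'(x)|\le10\eta+\eta\sqrt{\ell(x)}$ on $H^c$. At every $x\in\Lambda_u$, this gives $|f'(x)|\ge10\eta$, and so $|u'(x)|\ge10\eta LD>2$.

Choose bad vectors whose components $f_0$ form a maximal $\eta$-separated family. These components lie in the unit ball of $\cH_0$, so there are at most $(3/\eta)^r$ of them. Draw $\lfloor L^7\rfloor$ independent points of $H^c$ with density proportional to $\ell$ with respect to $\nu$. By \eqref{eq:hit}, they miss one of the chosen sets $\Lambda_u$ with probability at most $(3/\eta)^r\exp(-\lfloor L^7\rfloor/(4r))<1$. A draw that meets all these sets is the required $J'$.

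\medskip\noindent\emph{Conclusion.} The guide chooses (S3) with these $J$ and $J'$. Let $u^*\in\cU_a$ and $v$ be given by Lemma~\ref{lem:list} for $w$. By \eqref{eq:list}, $F_{u^*}\subset H$. On $F_{u^*}^c$ we have $|w|\le3$ and $|u^*-w+v|\le p^{-10}$, so
\[
\int_{F_{u^*}^c}(u^*)^2\,d\nu\le3\bigl(9(D+1)+2\norm v^2+1\bigr)\le600D .
\]
With \eqref{eq:J}, this shows that $u^*$ is $J$-admissible. It also satisfies $|u^*|\le2$ on $J'\subset H^c$. By \eqref{eq:list}, \eqref{eq:far} and \eqref{eq:skeleton}, $\nu(|u^*|\ge L^{171})\ge L^{79}/3$.

Let $u$ be the vector selected in (S3), and mark $E=\{|u|\ge L^{171}\}$. By maximality and admissibility, $L^{79}/3\le\nu(E)\le2D$. By the choice of $J'$, the vector $u$ is not bad. Since $L^{171}=LD$, Markov's inequality gives $\nu(E\setminus H)\le1$.

Returning to the whole piece by \eqref{eq:skeleton}, we find $\P(E\cap H)\ge L^{79}/(4d)$ and $\P(E)\le3D/d$. By \eqref{eq:read}, the guide stops with probability at least $cL^{79}/d$, at expected cost $\lesssim L^7+D^2/d$. This proves \eqref{eq:goal} and completes the proof of Proposition~\ref{prop:round}. \qed

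\end{document}
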